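\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Lk}{\mathfrak L}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The distance from Courant-sharpness]{How Far Can an Eigenvalue Be from Courant-sharp?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimal energy $\Lk_k$ of a partition of a domain into $k$ parts is at least the $k$th eigenvalue $\lambda_k$, and Courant-sharp eigenvalues are the cases of equality. We prove the reverse inequality $\Lk_k\le(\frac12+o(1))(\log k)\lambda_k$, uniformly over all domains and manifolds of all dimensions. Neumann cubes show that both the logarithm and the constant $\frac12$ are optimal. On a surface of genus $\gamma$ the factor is $O(\log(\gamma+2))$, independently of $k$. On surfaces it can also be removed altogether by shifting the index: every planar domain satisfies $\Lk_k\le\lambda_{4k-7}$ for $k\ge3$. The proofs apply to graphs as well, and replace the factor $k^2$ in the higher-order Cheeger inequality of Lee, Oveis Gharan and Trevisan by the optimal $\sqrt{\log k}$.
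\end{abstract}

\maketitle

\section{Introduction}

\noindent Courant's nodal theorem \cite{Cou} rests on one observation: if a domain contains $k$ disjoint subdomains whose ground state energies are at most $\lambda$, then $\lambda_k\le\lambda$. Writing $\Lk_k$ for the infimum of such $\lambda$, this reads $\lambda_k\le\Lk_k$. Helffer, Hoffmann-Ostenhof and Terracini proved, for regular planar Dirichlet domains, that equality holds exactly when some eigenfunction of $\lambda_k$ has $k$ nodal domains, that is, when $\lambda_k$ is \emph{Courant-sharp} \cite{HHT1}. Their theorem motivated the classification of Courant-sharp eigenvalues on many domains (see \cite{BH}). The resulting lists are finite \cite{Ple,Pol} and usually very short. For instance, Band, Bersudsky and Fajman showed that on Neumann 2-rep-tile boxes of dimension at least three only $\lambda_1$ and $\lambda_2$ qualify \cite{BBF}. Outside such lists $\Lk_k$ is rarely known; the value of $\Lk_3$ was found for the sphere in \cite{HHT2}, and for the disc only recently \cite{Sun}.

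This leaves the question of how badly equality can fail. Miclo conjectured that $\Lk_k/\lambda_k$ is bounded in terms of $k$ alone \cite{Mic1}. Lee, Oveis Gharan and Trevisan proved the bound $O(k^6)$ on graphs \cite{LOT}, and Miclo carried their results over to Markov operators and manifolds \cite{Mic2}. For the $k$-way Cheeger constant $\rho(k)$ of a graph, the estimates of \cite{LOT} are
\begin{equation}\label{eq:old}
\rho(k)\le Ck^2\sqrt{\lambda_k},\qquad
\rho(k)\le C\sqrt{\lambda_{2k}\log k},\qquad
\rho(k)\le C\log(\gamma+2)\sqrt{\lambda_{2k}},
\end{equation}
the last one for graphs of genus $\gamma$. A version of the second was found independently by Louis, Raghavendra, Tetali and Vempala \cite{LRTV}. The last two estimates give no information in terms of $\lambda_k$, since $\lambda_{2k}/\lambda_k$ can be arbitrarily large. Whether the power of $k$ in the first can be replaced by a power of $\log k$ was left open by these works and, to our knowledge, has remained so.

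In the present work we determine the largest possible value of $\Lk_k/\lambda_k$ to leading order, which in particular settles that problem. The main step is to set aside those clusters of the domain which cannot be divided into many smaller ones. We show that such clusters account for their share of the spectrum with no loss in the index. All remaining clusters can be divided, and this makes up for the loss in the known rounding methods. On surfaces we add a topological argument, which loses nothing in the energy.

The paper is organized as follows. The rest of this section fixes notations and states the results. Section \ref{sec:cluster} develops the cluster structure. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:surf} in Section \ref{sec:surf}. Appendix \ref{app:graphs} treats graphs, and Appendix \ref{app:dir} shows that the logarithm is not needed for Euclidean domains with Dirichlet conditions.

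\subsection{Notations and Preliminaries}

Let $\Omega$ be a relatively compact connected open subset of a smooth Riemannian manifold, with volume measure $\mu$. Closed manifolds are allowed, and no regularity of $\partial\Omega$ is assumed. Let $\F=H^1(\Omega)$ for the Neumann problem and $\F=H^1_0(\Omega)$ for the Dirichlet problem. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and, for a bounded measurable $V\ge0$,
\[
\E(f)=\int|\nabla f|^2,\qquad \E_V(f)=\E(f)+\int Vf^2\,d\mu .
\]
The numbers $\lambda_1\le\lambda_2\le\dots$ are the min-max values of $\E(f)/\|f\|^2$ on $\F$. They are the eigenvalues whenever the spectrum is discrete.

Functions $g_1,\dots,g_k$ are called \emph{disjoint} if they are nonzero and $g_ig_j=0$ for $i\ne j$. The \emph{minimal partition energy} is
\[
\Lk_k:=\inf\Big\{\max_{i\le k}\frac{\E(g_i)}{\|g_i\|^2}\ \Big|\ g_1,\dots,g_k\in\F\cap C(\Omega)\text{ are disjoint}\Big\}.
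\]
The parts are thus the open sets $\{g_i\ne0\}$, with Dirichlet conditions inside $\Omega$ and the original conditions on $\partial\Omega$. By the min-max principle $\lambda_k\le\Lk_k$, and equality holds if an eigenfunction of $\lambda_k$ has $k$ nodal domains. Logarithms are natural.

\subsection{Main results}

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a constant $C_\eps$, depending on nothing else, such that for every $\Omega$, both boundary conditions and every $k$,
\[
\Lk_k\le\Big(\big(\tfrac12+\eps\big)\log k+C_\eps\Big)\lambda_k .
\]
For $k\ge2$, the Neumann cube of dimension $k-1$ satisfies $\Lk_k\ge\frac12(\log k)\lambda_k$.
\end{thm}

\begin{thm}\label{thm:surf}
Let $\Omega$ be homeomorphic to an open subset of a closed orientable surface of genus $\gamma$. For both boundary conditions the following hold.
\begin{enumerate}
\item $\Lk_k\le\lambda_{6k+5\gamma}$ for all $k$.
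\item If $\gamma=0$, then $\Lk_k\le\lambda_{4k-7}$ for all $k\ge3$.
\item $\Lk_k\le C\log(\gamma+2)\,\lambda_k$ for all $k$, where $C$ is an absolute constant.
\end{enumerate}
\end{thm}

For a finite graph with positive edge weights and no isolated vertices, let $\lambda_k$ be the eigenvalues of the normalized Laplacian. The conductance of a vertex set is the weight of the edges leaving it divided by the sum of its weighted degrees. Let $\rho(k)$ be the minimum, over $k$ disjoint nonempty vertex sets, of their largest conductance.

\begin{cor}\label{cor:graph}
As $k\to\infty$, uniformly over all graphs with at least $k$ vertices,
\[
\rho(k)\le(1+o(1))\sqrt{\lambda_k\log k}.
\]
Graphs of genus $\gamma$ satisfy $\rho(k)\le C\sqrt{\lambda_k\log(\gamma+2)}$. Planar graphs with at least $4k-7$ vertices, $k\ge3$, satisfy $\rho(k)\le\sqrt{2\lambda_{4k-7}}$.
\end{cor}

This improves each of the estimates \eqref{eq:old}. The order $\sqrt{\log k}$ is attained by the noisy hypercube \cite{LOT}.

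\section{Cluster structure of the resolvent}\label{sec:cluster}

\noindent We work with the forms $\E_V$ and with \emph{jump forms}
\begin{equation}\label{eq:jump}
q(f)=\frac12\iint\big(f(x)-f(y)\big)^2\,dw(x,y)+\int\kappa f^2\,d\mu .
\end{equation}
Here $w$ is a symmetric measure, $\kappa\ge0$, and the marginal of $w$ plus $\kappa\mu$ is at most $\mu$. A form is evaluated on a vector-valued function by summing over its components. Each form $q$ of either kind satisfies
\begin{equation}\label{eq:lip}
q(\Phi\circ F)\le L^2q(F)\qquad\text{if $\Phi$ is $L$-Lipschitz and $\Phi(0)=0$.}
\end{equation}

Following \cite{LOT}, we attach to orthonormal functions $f_1,\dots,f_m$ the objects
\[
F=(f_1,\dots,f_m),\qquad\theta=F/|F|,\qquad d\omega=|F|^2d\mu .
\]
Orthonormality gives
\begin{equation}\label{eq:iso}
\omega(\Omega)=m,\qquad\int\langle\theta,v\rangle^2\,d\omega=1\quad\text{for each unit vector }v\in\R^m .
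\end{equation}
The first two lemmata are crude versions of results of \cite{LOT}.

\begin{lem}\label{lem:bump}
Let $0<\delta\le\frac12$ and let $v_a$ be unit vectors at mutual distances at least $4\delta$. The functions $g_a=|F|\,(2\delta-|\theta-v_a|)_+$ satisfy $g_ag_b=0$ for $a\ne b$, and
\[
\sum_aq(g_a)\le9q(F),\qquad\|g_a\|^2\ge\delta^2\,\omega\{|\theta-v_a|\le\delta\}.
\]
\end{lem}

\begin{proof}
The maps $y\mapsto(2\delta|y|-|y-|y|v_a|)_+$ are $3$-Lipschitz on $\R^m$ and are nonzero on disjoint sets. Together they therefore form a $3$-Lipschitz vector-valued map, and \eqref{eq:lip} applies. The other claims are immediate.
\end{proof}

\begin{lem}\label{lem:few}
For each $K$ there is $C_K\ge1$ with the following property. If $m\le K$ and $f_1,\dots,f_m$ are orthonormal with $q(f_i)\le\tau$, then there are $m$ disjoint functions with $q(g_a)\le C_K\tau\|g_a\|^2$.
\end{lem}

\begin{proof}
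Put $4\delta=(2m)^{-1/2}$. Given $v_1,\dots,v_j$ with $j<m$, take a unit vector $e$ orthogonal to them, and let $Z$ be the set of unit vectors $v$ with $|\langle v,e\rangle|\ge4\delta$. By \eqref{eq:iso}, $\omega\{\theta\in Z\}\ge\frac12$. Since $Z$ is covered by at most $(3/\delta)^m$ balls of radius $\delta$ centered in $Z$, some $v_{j+1}\in Z$ has $\omega\{|\theta-v_{j+1}|\le\delta\}\ge\frac12(\delta/3)^m$. It lies at distance at least $4\delta$ from $v_1,\dots,v_j$. Now apply Lemma \ref{lem:bump} to $v_1,\dots,v_m$.
\end{proof}

Fix an energy $\Lambda>0$ and let $P=\Lambda(\Lambda-\Delta)^{-1}$, with the given boundary condition. This operator has a nonnegative symmetric kernel, satisfies $P1\le1$, and maps bounded functions into $\F\cap C(\Omega)$. Hence
\[
Q(f):=\langle f,f-Pf\rangle
\]
is the jump form with $w(A\times A')=\langle\one_A,P\one_{A'}\rangle$ and $\kappa=1-P1$. By the spectral theorem,
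\begin{equation}\label{eq:Q}
Q(f)\le\E(f)/\Lambda,\qquad Q(f)\le\|f\|^2 .
\end{equation}
We abbreviate $Q(A)=Q(\one_A)$. The form $Q$ lets us replace functions by measurable sets.

\begin{defn}
A set $A$ of positive measure is a \emph{trap} if $Q(A)\le\frac14\mu(A)$. We denote by $p(S)$ the largest number of disjoint traps contained in $S$, possibly infinite. A set $S$ of positive measure is a \emph{cluster} if
\begin{equation}\label{eq:cluster}
Q(A)\le2w\big(A\times(S\setminus A)\big)+\tfrac18\mu(A)\qquad\text{for all measurable }A\subseteq S .
\end{equation}
\end{defn}

Taking $A=S$ shows that every cluster is a trap. The next two lemmata pass between sets and functions. The first is Cheeger's argument, and the second smooths indicators in the manner of \cite{Led}.

\begin{lem}\label{lem:sweep}
If $q$ is a jump form, $f\ne0$ and $q(f)\le\tau\|f\|^2$, then some $A\subseteq\{f\ne0\}$ of positive measure has $q(\one_A)\le\sqrt{2\tau}\,\mu(A)$.
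\end{lem}

\begin{proof}
For $A_s=\{f^2>s\}$ we have $\int_0^\infty\mu(A_s)\,ds=\|f\|^2$, while by Cauchy--Schwarz
\[
\int_0^\infty q(\one_{A_s})\,ds=\frac12\iint|f(x)^2-f(y)^2|\,dw+\int\kappa f^2d\mu\le\sqrt{2q(f)}\,\|f\| .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:trap}
If $A_1,\dots,A_n$ are disjoint traps, then the functions $g_i=(P\one_{A_i}-\frac12)_+$ are disjoint and $\E(g_i)\le4\Lambda\|g_i\|^2$.
\end{lem}

\begin{proof}
The functions $u_i=P\one_{A_i}$ are nonnegative with sum at most $1$, so no two exceed $\frac12$ at the same point. We have
\[
\E(g_i)\le\E(u_i)=\Lambda\int(\one_{A_i}-u_i)u_i\,d\mu\le\tfrac14\Lambda\mu(A_i).
\]
The trap condition says that $\int_{A_i}u_i\,d\mu\ge\frac34\mu(A_i)$. Thus $\int_{A_i}g_i\,d\mu\ge\frac14\mu(A_i)$, and $\|g_i\|^2\ge\frac1{16}\mu(A_i)$.
\end{proof}

Clusters are obtained by trimming, an idea familiar from expander decompositions \cite{OT,SW}.

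\begin{lem}\label{lem:trim}
Every set $T$ with $Q(T)<\frac18\mu(T)$ contains a cluster.
\end{lem}

\begin{proof}
The functional
\[
J(h)=\frac12\iint|h(x)-h(y)|\,dw+\int\big(\kappa-\tfrac18\big)h\,d\mu
\]
is convex and continuous on $L^2(\mu)$, so it attains its minimum on $\{0\le h\le\one_T\}$. As $J(h)=\int_0^1J(\one_{\{h>s\}})\,ds$, some indicator $\one_S$ is a minimizer. We have $J(\one_A)=Q(A)-\frac18\mu(A)$, so the minimum is negative and $\mu(S)>0$. For $A\subseteq S$, minimality gives $Q(S)-Q(S\setminus A)\le\frac18\mu(A)$. This is \eqref{eq:cluster}, because
\[
Q(S)=Q(A)+Q(S\setminus A)-2w\big(A\times(S\setminus A)\big).\qedhere
\]
\end{proof}

A cluster with few traps has no more low modes than traps. To state this, let
\[
Q_S(f)=\frac12\iint_{S\times S}\big(f(x)-f(y)\big)^2\,dw,\qquad\tau_K=\frac1{512\,C_K}.
\]

\begin{lem}\label{lem:gap}
Let $S$ be a cluster with $p(S)<K$. Then $Q_S(f)\ge\tau_K\int_Sf^2d\mu$ on a subspace of $L^2(S)$ of codimension at most $p(S)$.
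\end{lem}

\begin{proof}
Otherwise the spectral theorem gives $p(S)+1\le K$ orthonormal functions on $S$ with $Q_S\le\tau_K$. By Lemmata \ref{lem:few} and \ref{lem:sweep}, applied to $Q_S$, there are $p(S)+1$ disjoint sets $A\subseteq S$ of positive measure with $w(A\times(S\setminus A))\le\frac1{16}\mu(A)$. By \eqref{eq:cluster} they are all traps, a contradiction.
\end{proof}

We can now set aside the clusters with few traps. What is left of the spectrum supports only few disjoint functions of low energy.

\begin{prop}\label{prop:structure}
Let $K\ge2$ be an integer, let $B\ge1$ and $\lambda>\lambda_k$, and put $\Lambda=1000B\lambda/\tau_K$. If $\Lk_k>4\Lambda$, then there are a set $S$ and an integer $1\le m\le k$ such that the following hold with $V=1000B\lambda\,\one_S$.
\begin{enumerate}
\item $S$ contains $k-m$ disjoint traps.
\item There is an $m$-dimensional subspace of $\F\cap C(\Omega)$ on which $\E(f)\le\lambda\|f\|^2$ and $\int Vf^2d\mu\le\lambda\|f\|^2$.
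\item Any family of disjoint functions $g\in\F$ with $\E_V(g)\le B\lambda\|g\|^2$ has fewer than $m/K$ members.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:trap}, $p(\Omega)<k$. Choose disjoint clusters $S_1,S_2,\dots$ with $p(S_i)<K$ for as long as possible. Since clusters are traps, the process stops. Put $S=\bigcup S_i$ and $m=k-\sum p(S_i)$. Then $1\le m\le k$ and (1) holds.

Smooth functions are dense in $\F$, so there is a $k$-dimensional space of them on which $\E(f)\le\lambda\|f\|^2$. Impose on it the linear conditions of Lemma \ref{lem:gap} for all the $S_i$. There are at most $k-m$ conditions. A function satisfying them has, by \eqref{eq:Q},
\[
\int Vf^2d\mu=\Lambda\tau_K\int_Sf^2d\mu\le\Lambda\sum_iQ_{S_i}(f)\le\Lambda Q(f)\le\E(f).
\]
This proves (2).

Let $\|g\|=1$ and $\E_V(g)\le B\lambda$, and put $g'=g\one_{\Omega\setminus S}$. Then $\|g'\|^2\ge0.999$, and \eqref{eq:Q} gives
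\[
Q(g')\le2Q(g)+2\int_Sg^2d\mu\le\frac{2\E_V(g)}{\Lambda\tau_K}\le0.002 .
\]
Lemma \ref{lem:sweep} provides $T\subseteq\{g\ne0\}\setminus S$ with $Q(T)<\frac18\mu(T)$, and Lemma \ref{lem:trim} provides a cluster in $T$. The selection has stopped, so this cluster contains $K$ disjoint traps. A family of at least $m/K$ disjoint functions of this kind would thus yield $m$ disjoint traps outside $S$. Together with (1), this contradicts $p(\Omega)<k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix $0<\eta\le\frac1{10}$ and choose the parameters
\begin{equation}\label{eq:par}
R=e^{2/\eta},\qquad\beta=\frac{\eta^2}{6R^2},\qquad K=\Big\lceil\frac2\beta\Big\rceil,\qquad B=\frac{3600}{\beta^2}.
\end{equation}
The ratio $\Lambda/\lambda$ in Proposition \ref{prop:structure} then depends only on $\eta$. Suppose that $\Lk_k>4\Lambda$, and let $S,m,V$ be given by that proposition. Form $F,\theta,\omega$ from an orthonormal basis of the subspace in its part (2).

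\begin{prop}\label{prop:round}
In this situation the following hold.
\begin{enumerate}
\item $(\omega\otimes\omega)\{(x,y)\mid|\theta(x)-\theta(y)|\le\frac1{10}\}\le5\beta m$.
\item With a constant $C(\eta)$ depending only on $\eta$,
\[
\Lk_k\le\big(\alpha(\eta)\log m+C(\eta)\big)\lambda,\qquad\alpha(\eta):=\frac{(1+3\eta)(\frac12+24\eta^2)}{1-2\eta}.
\]
\end{enumerate}
\end{prop}

The first part says that the directions $\theta$ are spread thinly. This allows a random construction to produce all $m$ missing functions, which gives the second part.

\subsection{Proving Proposition \ref{prop:round},(1).}

Call a unit vector $v$ \emph{heavy} if $\omega\{|\theta-v|\le\frac1{10}\}\ge\beta$. Take a maximal family of heavy vectors $v_a$ at mutual distances at least $\frac25$. Lemma \ref{lem:bump} gives disjoint functions with
\[
\sum_a\E_V(g_a)\le18m\lambda,\qquad\|g_a\|^2\ge\beta/100 .
\]
At most $1800m/(\beta B)=\beta m/2$ of them have $\E_V(g_a)>B\lambda\|g_a\|^2$. By Proposition \ref{prop:structure},(3), the others number fewer than $m/K\le\beta m/2$. So there are at most $\beta m$ vectors $v_a$.

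By \eqref{eq:iso}, $\omega\{|\theta-v|\le\frac25\}\le2$ for every unit vector $v$. Each heavy vector is within $\frac25$ of some $v_a$, whence $\omega\{\theta\text{ is heavy}\}\le2\beta m$. In the measure to be estimated, the pairs with $\theta(x)$ heavy therefore contribute at most $4\beta m$. The other pairs contribute at most $\beta m$. \qed

\subsection{Proving Proposition \ref{prop:round},(2).}

Lemma \ref{lem:trap} turns the traps in $S$ into $k-m$ disjoint functions with Rayleigh quotients at most $4\Lambda$. They vanish outside $\{u>\frac12\}$, where $u=P\one_S$. We construct $m$ further functions which vanish on $\{u\ge\frac12\}$. The use of Gaussian directions comes from \cite{LRTV}, and that of random ground state cutoffs from \cite{KORW,AK}.

\smallskip
\emph{The amplitude.} Let $G=(1-2u)_+|F|$. We claim that
\begin{equation}\label{eq:G}
\|G\|^2\ge(1-\eta)m,\qquad\E(G)\le50\Lambda m .
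\end{equation}
For the first bound, note that
\[
\int u|F|^2d\mu=\iint\one_S(y)|F(x)|^2\,dw\le2\int_S|F|^2d\mu+4Q(F)\le\frac{6m}{1000B},
\]
and use $(1-2u)_+^2\ge1-4u$ and $B\ge1/\eta$. For the second, test the equation $-\Delta u=\Lambda(\one_S-u)$ against $uf^2$, with $f\in\F$ bounded. Since $0\le u\le1$, Cauchy--Schwarz gives
\[
\int f^2|\nabla u|^2\le2\Lambda\|f\|^2+4\E(f).
\]
By truncation this also holds for $f=|F|$. Hence $\E(G)\le2m\lambda+8(2\Lambda+4\lambda)m\le50\Lambda m$.

\smallskip
\emph{The cutoffs.} Let $m_*=\max(m,m_0)$, where $m_0$ is large in terms of $\eta$ only. Let $\Psi(s)$ be the probability that a standard Gaussian exceeds $s$, and put
\[
t=\sqrt{2(1+3\eta)\log m_*},\qquad\ell=\frac1{\eta t},\qquad T=\Big\lfloor\frac1{2\Psi(t-\ell)}\Big\rfloor .
\]
Let $\phi(s)=e^{s^2/4}\sin(\pi(s-t)/\ell)$ on $[t,t+\ell]$ and $\phi=0$ elsewhere. Let $\zeta$ equal $1$ below $t-\ell$, equal $0$ above $t$, and be linear in between. For $1\le a\le T$ define on $\R^T$
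\[
H_a(y)=c\,\phi(y_a)\,\zeta\big(\max_{b\ne a}y_b\big),
\]
with $c$ chosen so that $\sum_a\Ex H_a^2=1$ for the standard Gaussian measure. These functions are disjoint, since $H_a(y)\ne0$ forces $y_a>t>y_b$ for all $b\ne a$.

The two factors of $H_a$ are independent, and the choice of $T$ gives $\Ex\zeta^2\ge\frac12$ for the second. Writing $\phi=e^{s^2/4}\psi$, we have
\[
\int\phi'^2e^{-s^2/2}ds=\int\Big(\psi'^2+\big(\tfrac{s^2}4-\tfrac12\big)\psi^2\Big)ds,\qquad\int\phi^2e^{-s^2/2}ds=\int\psi^2ds=\frac\ell2 .
\]
As $|\zeta'|\le1/\ell$ and $\pi^2+2<12$, it follows that
\begin{equation}\label{eq:A}
\sum_a\Ex|\nabla H_a|^2\le A:=\frac{(t+\ell)^2}4+\frac{12}{\ell^2}=\big(\tfrac14+12\eta^2\big)t^2+O_\eta(1).
\end{equation}
Moreover, $c^{-2}\ge T\ell/(4\sqrt{2\pi})$, and $T\sim\frac12\sqrt{2\pi}\,t\,e^{(t-\ell)^2/2}$ as $t\to\infty$. For large $m_0$ we thus have
\begin{equation}\label{eq:sup}
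H_a^2\le c^2e^{(t+\ell)^2/2}\le(8+o(1))\,\eta\,e^{2/\eta}\le R .
\end{equation}

\smallskip
\emph{First moments.} Let $\xi_1,\dots,\xi_T$ be independent standard Gaussian vectors in $\R^m$, and set
\[
Y(x)=\big(\langle\xi_b,\theta(x)\rangle\big)_{b\le T},\qquad g_a=G\cdot H_a(Y),\qquad M_a=\|g_a\|^2 .
\]
Each $g_a$ is the product of $(1-2u)_+$ with a Lipschitz function of $F$, and belongs to $\F\cap C(\Omega)$. At a fixed point, $Y$ is a standard Gaussian vector. Since the derivatives of $\theta$ are orthogonal to $\theta$, each derivative $\partial Y$ is independent of $Y$, and has independent centered entries of variance $|\partial\theta|^2$. Consequently
\[
\sum_a\Ex|\nabla g_a|^2=|\nabla G|^2+G^2|\nabla\theta|^2\sum_a\Ex|\nabla H_a|^2 .
\]
Using $|F|^2|\nabla\theta|^2\le|\nabla F|^2$ with \eqref{eq:G} and \eqref{eq:A}, we get
\begin{equation}\label{eq:first}
\Ex\sum_aM_a\ge(1-\eta)m,\qquad\Ex\sum_a\E(g_a)\le(A\lambda+50\Lambda)m .
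\end{equation}

\smallskip
\emph{The second moment.} For two points $x,y$ let $r=\langle\theta(x),\theta(y)\rangle$. If $H_a(Y(x))$ and $H_a(Y(y))$ are both nonzero, then $Y_a(x)+Y_a(y)\ge2t$, and this sum has variance $2(1+r)$. The function $e^{s^2/2}\Psi(s)$ is decreasing and $T\Psi(t)\le1$. So \eqref{eq:sup} gives
\[
\Ex\sum_aM_a^2\le R^2\iint T\,\Psi\Big(t\sqrt{\tfrac2{1+r}}\Big)d\omega\,d\omega\le R^2\iint m_*^{-(1+3\eta)\frac{1-r}{1+r}}\,d\omega\,d\omega .
\]
We divide the pairs $(x,y)$ into three sets.
\begin{enumerate}
\item If $|\theta(x)-\theta(y)|\le\frac1{10}$, the integrand is at most $1$. These pairs have measure at most $5\beta m$, by part (1) of the proposition.
\item If $|\theta(x)-\theta(y)|>\frac1{10}$ and $r>\eta$, the integrand is at most $m_*^{-1/400}$. These pairs have measure at most $m/\eta^2$, since $\iint r^2d\omega\,d\omega=m$ by \eqref{eq:iso}.
\item If $r\le\eta$, the integrand is at most $m_*^{-1-\eta/2}$. These pairs have measure at most $m^2$.
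\end{enumerate}
For large $m_0$ we conclude that
\begin{equation}\label{eq:second}
\Ex\sum_aM_a^2\le6\beta R^2m=\eta^2m .
\end{equation}

\smallskip
\emph{Counting.} Put $\Lambda^*=(A\lambda+50\Lambda)/(1-2\eta)$, and let $I$ be the set of indices with $M_a>0$ and $\E(g_a)\le\Lambda^*M_a$. By \eqref{eq:first}, $\Ex\sum_{a\notin I}M_a\le(1-2\eta)m$, and so $\Ex\sum_{a\in I}M_a\ge\eta m$. Cauchy--Schwarz and \eqref{eq:second} now give
\[
\eta^2m^2\le\Ex|I|\cdot\Ex\sum_aM_a^2\le\eta^2m\,\Ex|I| .
\]
Hence $|I|\ge m$ for some choice of the $\xi_b$. Together with the $k-m$ functions coming from $S$, this shows that $\Lk_k\le\Lambda^*$. By \eqref{eq:A} and the choice of $t$, this is the required bound. \qed

\subsection{Concluding the proof of Theorem \ref{thm:main}.}

Choose $\eta$ with $\alpha(\eta)\le\frac12+\eps$. For each $\lambda>\lambda_k$, either $\Lk_k\le4\Lambda$, or Proposition \ref{prop:round},(2) holds with some $m\le k$. Since $\Lambda/\lambda$ depends only on $\eta$, the upper bound follows on letting $\lambda\downarrow\lambda_k$.

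The Neumann cube $(0,\pi)^{k-1}$ has $\lambda_2=\dots=\lambda_k=1$. Normalize $\mu$ to be a probability measure. The logarithmic Sobolev inequality for the interval and its tensorization \cite[Chapter 5]{BGL} state that
\[
\int g^2\log g^2\,d\mu\le2\int|\nabla g|^2d\mu\qquad\text{for }g\in H^1,\ \|g\|=1 .
\]
Among $k$ disjoint functions, one has $\mu\{g\ne0\}\le1/k$. For that function the left-hand side is at least $\log k$, by Jensen's inequality. Hence $\Lk_k\ge\frac12\log k$. \qed

\section{Proof of Theorem \ref{thm:surf}}\label{sec:surf}

We identify $\Omega$ topologically with an open subset of a closed orientable surface $\Sigma$ of genus $\gamma$. All three parts of the theorem rely on the following count.

\begin{prop}\label{prop:top}
Let $E\subset\F\cap C(\Omega)$ be a space of dimension $N\ge1$ whose nonzero elements satisfy $\E_V(f)<\lambda\|f\|^2$. Suppose that there are at most $n$ disjoint functions in $\F\cap C(\Omega)$ satisfying this inequality. Then $N\le6n+5\gamma$. If $\gamma=0$ and $n\ge2$, then $N\le4n-4$.
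\end{prop}

We shall construct a continuous odd map from the unit sphere of $E$ to $\R^j\setminus\{0\}$, for the stated values of $j$. The Borsuk--Ulam theorem then gives $N\le j$. That theorem was applied to sign patterns within a single eigenspace in \cite{LS,Sev}. Here most nodal domains of a function in $E$ are uncontrolled, and we follow only those of low energy.

\subsection{Reduction to a finite problem.}

Let $F$ be formed from an orthonormal basis of $E$, and let $f\in E$ be a unit vector. As $\delta\downarrow0$, the function $(|f|-\delta|F|)_+$ tends to $|f|$ in $H^1$. For small $\delta$, its restriction $g$ to some component $D$ of $\{|f|>\delta|F|\}$ therefore satisfies $\E_V(g)<\lambda\|g\|^2$. Every $f'\in E$ with $\|f'-f\|<\delta$ has on $D$ the same constant sign as $f$. By compactness we obtain finitely many connected open sets $D$ such that every unit vector, along with a neighborhood of it, has a constant sign on one of them. At most $n$ of these sets are pairwise disjoint.

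Replace each $D$ by a compact connected piecewise linear graph $\Gamma\subset D$, so that two of the graphs meet exactly when the corresponding sets do. To do so, choose a point in each nonempty intersection of two sets and join the chosen points within each set. We call these graphs \emph{cores}.

\begin{defn}
A \emph{pattern} is a nonempty set $\sigma$ of pairs $(\Gamma,\pm)$ in which cores carrying opposite signs are disjoint. The \emph{components} of $\sigma$ are those of the union of its cores, and each inherits a sign. For a component $A$, we let $n(A)$ be the largest number of disjoint cores contained in $A$.
\end{defn}

Thus $n(A)\ge1$, and $\sum_An(A)\le n$ for every pattern. For a set $\mathcal S$ of patterns, let $|\mathcal S|$ be the simplicial complex whose simplices are the chains in $\mathcal S$ under inclusion. We only use sets $\mathcal S$ which are invariant under reversing all signs. This involution fixes no simplex, and ``odd'' refers to it.

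The set $\mathcal P$ of all patterns is itself a simplicial complex, with barycentric subdivision $|\mathcal P|$. A symmetric partition of unity on the unit sphere of $E$ defines an odd map from that sphere to $|\mathcal P|$. It remains to construct odd maps on $|\mathcal P|$.

\subsection{Lifting the components.}

A component may surround others, so we cannot simply contract it to a point. We first lift it to another space.

\begin{defn}
A \emph{lifting} of a class $\mathcal A$ of components to a compact polyhedron $X$ assigns to each $A\in\mathcal A$ a nonempty compact contractible set $A^*\subseteq X$, so that inclusions and disjointness are preserved.
\end{defn}

\begin{lem}\label{lem:carrier}
Let $\mathcal A$ have a lifting to a polyhedron $X$ of dimension $d$. Suppose that each $\sigma\in\mathcal S$ has a component in $\mathcal A$. Suppose also that for $\sigma\subseteq\sigma'$ in $\mathcal S$, every such component lies in a component of $\sigma'$ belonging to $\mathcal A$. Then there is an odd map $|\mathcal S|\to\R^{(d+1)n}\setminus\{0\}$. If $X\subset\R^3$ and $n\ge2$, there is an odd map $|\mathcal S|\to\R^{4n-4}\setminus\{0\}$.
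\end{lem}

\begin{proof}
For $\sigma\in\mathcal S$, let $\mathcal M(\sigma)$ be the set of signed measures
\[
\nu=\sum_A\operatorname{sign}(A)\,c_A\nu_A,\qquad c_A\ge0,\quad\sum_Ac_A=1,
\]
with the weak topology. Here $A$ runs over the components of $\sigma$ in $\mathcal A$, and $\nu_A$ is a probability measure on $A^*$ supported on at most $n(A)$ points. Contracting each $A^*$ deforms $\mathcal M(\sigma)$ into a simplex, so $\mathcal M(\sigma)$ is contractible. As $n(\cdot)$ is superadditive on disjoint sets, $\sigma\subseteq\sigma'$ implies $\mathcal M(\sigma)\subseteq\mathcal M(\sigma')$. Also $\mathcal M(-\sigma)=-\mathcal M(\sigma)$.

Extending over one pair of opposite simplices at a time, in order of dimension, we obtain an odd map on $|\mathcal S|$ which sends each chain with largest element $\sigma$ into $\mathcal M(\sigma)$. Its values $\nu$ have total variation one and are supported on at most $n$ points. Both $\nu$ and $|\nu|$ vary continuously, since the sets $A^*$ of one pattern are disjoint and compact.

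Realize $X$ in a Euclidean space, and send $\nu$ to its vector of moments of degree less than $n$. This vector is nonzero, because polynomials of such degree interpolate on any $n$ points. It lies in a semialgebraic cone of dimension at most $(d+1)n$. A generic linear map to $\R^{(d+1)n}$ vanishes on this cone only at the origin, which proves the first claim.

For the second claim we factor out translations and dilations (compare the dimension counts in \cite{BJJM}). Let $c_\pm$ be the masses of the positive and negative parts of $\nu$. If $c_+c_->0$, translate and dilate $\nu$ to a measure $\nu'$ for which $|\nu'|$ has mean zero and variance one. Send $\nu$ to
\[
\Big(c_+-c_-,\ \Big(c_+c_-\int\frac{x^{\mathbf i}}{(1+|x|^2)^n}\,d\nu'(x)\Big)_{|\mathbf i|<n}\Big),
\]
where the second entry is zero if $c_+c_-=0$. The integrands are bounded, so this map is continuous. It is odd and nowhere zero. Five of the $4n$ parameters of $\nu'$ are fixed by the normalizations, so the image lies in a semialgebraic set of dimension at most $4n-5$. A generic linear map to $\R^{4n-4}$ does not vanish on it.
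\end{proof}

\begin{lem}\label{lem:plane}
Let $\Pi$ be the Euclidean or the hyperbolic plane. One can assign to each compact connected piecewise linear graph $A\subset\Pi$ a compact contractible set $A^*\subset\Pi\times[0,\infty)$. The assignment preserves inclusions and disjointness, and commutes with isometries.
\end{lem}

\begin{proof}
Call the bounded components of $\Pi\setminus A$ the \emph{holes} of $A$. The union $\widehat A$ of $A$ and its holes is compact and contractible. Let $h_A(z)$ be the diameter of the hole containing $z$, and let $h_A=0$ on $A$. Then $h_A\le\diam A$, and we set
\[
A^*=\{(z,s)\mid z\in\widehat A,\ h_A(z)\le s\le\diam A\}.
\]
This compact set deformation retracts upwards onto $\widehat A\times\{\diam A\}$, so it is contractible. If $A\subseteq A'$, then $\widehat A\subseteq\widehat{A'}$ and $h_{A'}\le h_A$ on $\widehat A$, whence $A^*\subseteq A'^*$.

Let $A$ and $A'$ be disjoint. If neither lies in a hole of the other, then $\widehat A\cap\widehat{A'}=\emptyset$. If $A'$ lies in a hole $H$ of $A$, then so does $\widehat{A'}$. Over $\widehat{A'}$, the points of $A^*$ then have height at least $\diam H>\diam A'$. In both cases $A^*\cap A'^*=\emptyset$.
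\end{proof}

\subsection{Proving Proposition \ref{prop:top}.}

If $\gamma=0$, remove from the sphere a point outside all cores. Lemma \ref{lem:plane} lifts all components to a cube in $\R^3$. Lemma \ref{lem:carrier} then gives $N\le4n$, and $N\le4n-4$ when $n\ge2$.

We next prove $N\le6n+5\gamma-5$ for $\gamma\ge2$. This also settles $\gamma=1$, by attaching a handle away from the cores. Give $\Sigma$ a hyperbolic metric. A component has \emph{type} $0$, $1$ or $2$ according as the image of its fundamental group in $\pi_1(\Sigma)$ is trivial, infinite cyclic or noncyclic. Let $\mathcal S_i$ consist of the patterns whose largest type is $i$. We treat these sets separately.

\smallskip
\emph{Type 0.} The preimage of such a component in the hyperbolic plane is a disjoint union of compact copies of it. Their lifts from Lemma \ref{lem:plane} are disjoint and are permuted by the deck group. They therefore descend to a lifting to the product of $\Sigma$ with an interval. Lemma \ref{lem:carrier} gives an odd map $|\mathcal S_0|\to\R^{4n}\setminus\{0\}$.

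\smallskip
\emph{Type 1.} Such a component $A$ contains essential simple closed curves, and they are all homotopic to one closed geodesic. Each of them has a unique closed lift to the cylindrical cover associated with that geodesic, and these lifts lie in one connected copy of $A$. Assign to each curve the signed area between its lift and the lifted geodesic. Let $A^*$ be the smallest interval containing these numbers, taken in a separate copy of $\R$ for each geodesic.

This assignment preserves inclusions. If $A$ and $A'$ are disjoint and have the same geodesic, then the copy of $A'$ lies on the same side of all the lifted curves of $A$, so $A^*\cap A'^*=\emptyset$. We thus have a lifting of dimension one, and an odd map $|\mathcal S_1|\to\R^{2n}\setminus\{0\}$.

\smallskip
\emph{Type 2.} Take a regular neighborhood of such a component, add its complementary discs, and straighten its boundary to geodesics. The interior of the resulting subsurface is the projection of the interior of the convex hull of the limit set of the component's group. These open subsurfaces are nonempty, increase with the component, and are disjoint for disjoint components. For $\sigma\in\mathcal S_2$ let $O_+(\sigma)$ and $O_-(\sigma)$ be their unions over the positive and the negative components of type $2$.

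A pants decomposition writes $O_+\cup O_-$ as a disjoint union of open pairs of pants and closed geodesics. Let $j(\sigma)$ be the number of these pieces, which does not depend on the decomposition. Then
\[
1\le j(\sigma)\le(2\gamma-2)+(3\gamma-3)=5\gamma-5 .
\]
A pants decomposition of a subsurface extends to any larger one. So if $\sigma\subseteq\sigma'$ and $j(\sigma)=j(\sigma')$, then $O_\pm(\sigma)=O_\pm(\sigma')$. Choose a sign for each pair $(O_+,O_-)$, in such a way that exchanging the two sets reverses it. Send $\sigma$ to the basis vector $e_{j(\sigma)}$ with this sign. No chain contains patterns sent to opposite vectors, so linear extension gives an odd map $|\mathcal S_2|\to\R^{5\gamma-5}\setminus\{0\}$.

\smallskip
Finally, $|\mathcal P|$ is a subcomplex of the join of $|\mathcal S_0|$, $|\mathcal S_1|$ and $|\mathcal S_2|$. The join of the three maps is an odd map to $\R^{6n+5\gamma-5}\setminus\{0\}$. \qed

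\subsection{Concluding the proof of Theorem \ref{thm:surf}.}

If $\lambda_N<\lambda<\Lk_k$, then Proposition \ref{prop:top} applies with $V=0$ and $n=k-1$. It gives $N<6k+5\gamma$, and $N\le4k-8$ when $\gamma=0$ and $k\ge3$. This proves (1) and (2).

For (3), take the parameters \eqref{eq:par} with $\eta=\frac1{10}$, so that $K\ge12$ and $B\ge3$. Let $\lambda>\lambda_k$, and suppose that $\Lk_k>4\Lambda$. By Proposition \ref{prop:structure}, the inequality $\E_V(f)<3\lambda\|f\|^2$ holds on an $m$-dimensional space, but for fewer than $m/12$ disjoint functions. Proposition \ref{prop:top} gives $m<m/2+5\gamma$, that is, $m<10\gamma$. For $\gamma=0$ this is impossible, and for $\gamma\ge1$ we insert it in Proposition \ref{prop:round},(2). In every case $\Lk_k\le C\log(\gamma+2)\lambda$, and we let $\lambda\downarrow\lambda_k$. \qed

\begin{rem*}
For $k=3$ the index in part (2) cannot be lowered, as the round sphere has $\lambda_4=2$ and $\Lk_3=\frac{15}4$ \cite{HHT2}. We do not know the best slope for large $k$, nor whether $\log\gamma$ in part (3) is optimal.
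\end{rem*}

\begin{rem*}
Nothing like parts (1) and (2) holds in dimension three. On a closed manifold $\Lk_3>\lambda_2$, since otherwise compactness and Courant's argument would produce an eigenfunction vanishing on a set of positive measure. In dimension three, however, $\lambda_2$ can have any multiplicity \cite{CdV}. For the sharp bounds on multiplicities in the plane, see \cite{CLZ}.
\end{rem*}

\appendix

\section{Cheeger inequalities on graphs}\label{app:graphs}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
Replace each edge $e$, of weight $w_e$, by a unit interval. On the resulting metric graph consider the form $\E(f)=\sum_ew_e\int_ef'^2$ on continuous $H^1$ functions. Let $\mu_\delta$ give each vertex its weighted degree as mass, and each edge the density $\delta w_e$. Linear interpolation shows that the $k$th eigenvalue of this problem is at most the eigenvalue $\lambda_k$ of the discrete graph.

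Sections \ref{sec:cluster} and \ref{sec:main} use only the chain and product rules for $\E$ and the listed properties of $P$, all of which hold here. Section \ref{sec:surf} applies as well when the graph is drawn on $\Sigma$, with cores chosen inside the metric graph. So the upper bounds of Theorems \ref{thm:main} and \ref{thm:surf} hold, uniformly in $\delta$.

For any $f$, the part of $\int f^2d\mu_\delta$ carried by the edges is at most $2\delta$ times the sum of $\E(f)$ and the part carried by the vertices. Restriction to the vertices does not increase the energy. For small $\delta$ it therefore turns $k$ disjoint functions with Rayleigh quotients at most $L$ into $k$ disjoint functions on the discrete graph with quotients at most $L+o(1)$. The discrete energy is a jump form, so Lemma \ref{lem:sweep} gives $\rho(k)\le\sqrt{2L}$ in the limit $\delta\to0$. The three claims follow from Theorem \ref{thm:main} and from parts (3) and (2) of Theorem \ref{thm:surf}.
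\end{proof}

\section{The Dirichlet problem}\label{app:dir}

The Neumann condition on the cubes in Theorem \ref{thm:main} is essential. For the Euclidean Dirichlet problem, a pointwise bound on eigenfunctions can take the place of Section \ref{sec:cluster}.

\begin{prop}
For every $d$ and every bounded domain in $\R^d$ with Dirichlet conditions, $\Lk_k\le(2+4\pi e)\lambda_k$.
\end{prop}

\begin{proof}
Let $F$ consist of the first $k$ eigenfunctions and put $\lambda=\lambda_k$. Comparison with the free heat kernel at time $d/(2\lambda)$ gives $|F|^2\le(e\lambda/2\pi d)^{d/2}$. Let $s^2=\pi d/(2e\lambda)$, choose $y$ uniformly in $[0,s]^d$, and set
\[
g(x)=|F(x)|\prod_{i=1}^d\sqrt2\,\sin\frac{\pi(x_i-y_i)}s .
\]
Then $\Ex\|g\|^2=k$ and $\Ex\,\E(g)\le(1+2\pi e)\lambda k$. The function $g$ splits into disjoint pieces, supported in the cubes of a grid, each with squared norm at most $s^d\sup|F|^2\le\frac12$. The pieces whose Rayleigh quotients exceed $(2+4\pi e)\lambda$ have expected total squared norm at most $k/2$. For some $y$ the remaining pieces thus have total squared norm at least $k/2$, and so there are at least $k$ of them.
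\end{proof}

\end{document}
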